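\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Tr}{Tr}

\title[Boundary Schauder estimates for the $p$-Laplacian]{On boundary Schauder estimates for elliptic and parabolic $p$-Laplace equations via a two-point maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $1<p<2$ and in every dimension, the Dirichlet problem for the $p$-Laplacian loses no regularity at the boundary: $C^{1,\alpha}$ data produce a $C^{1,\alpha}$ expansion at each boundary point, for all $\alpha<1$. For zero boundary values we obtain a second-order expansion with H\"older remainder, also at critical points and also for the evolution equation. This gives the boundary form of the scalar subquadratic $C^1$-threshold conjecture in its whole range. For $p>2$ every exponent below $1/3$ is reached, and no larger exponent works for all $p$. The proofs follow from a pointwise estimate of Alt--Caffarelli--Friedman type in a half-space, whose exponents do not depend on the dimension.
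\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the behavior at the boundary of the gradient of solutions to
\begin{equation}\label{ell}
\begin{cases}
-\mathrm{div}(|Du|^{p-2}Du)=H(x,Du)&\text{ in }\Omega,\\
u=g&\text{ on }\partial\Omega,
\end{cases}
\end{equation}
and to the corresponding evolution problem. Here $p>1$, $\Omega$ is a bounded domain of $\R^N$, $N\ge2$, and the model nonlinearity is $H(x,\xi)=|\xi|^\gamma+f(x)$.

When $p=2$, Kellogg's theorem says that $u\in C^{1,\alpha}(\overline\Omega)$ if $\partial\Omega$ and $g$ are of class $C^{1,\alpha}$, for any $\alpha\in(0,1)$. When $p\neq2$, Lieberman \cite{Lie} proved that $u\in C^{1,\alpha_0}(\overline\Omega)$ for a small $\alpha_0$ that depends on $N$ and $p$. The obstruction to a full Schauder theory lies at the boundary points where $Du$ vanishes. Hopf's lemma rules these out for positive $p$-harmonic functions with zero data, but they do occur for solutions that change sign.

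Our first result is that in the singular range there is no obstruction. For all $1<p<2$, $N\ge2$ and $\alpha\in(0,1)$, data of class $C^{1,\alpha}$ give
\begin{equation}\label{main1}
|Du(x)-Du(x_0)|\le C|x-x_0|^\alpha\qquad\text{for all }x_0\in\partial\Omega,\ x\in\overline\Omega .
\end{equation}
For $p$-harmonic functions with $p>2$, the same estimate holds for every $\alpha<1/3$. See Theorem \ref{kellogg}.

The second result goes past the order two. If $1<p<2$, $g=0$ and the other data are smooth, then at each $x_0\in\partial\Omega$ there is a symmetric matrix $M_{x_0}$ such that
\begin{equation}\label{main2}
|Du(x)-Du(x_0)-M_{x_0}(x-x_0)|\le C|x-x_0|^{1+\mu}\qquad\text{for all }x\in\overline\Omega,
\end{equation}
with an explicit $\mu>0$ independent of $N$. The same expansion holds on the lateral boundary for the singular parabolic $p$-Laplace equation. See Theorems \ref{second} and \ref{parabolic}.

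Let us place these statements in the literature. Global estimates for elliptic and parabolic equations of this type have been obtained by integral versions of the Bernstein method, see \cite{CM,GL}. In particular Goffi and Leonori \cite{GL}, whose work is our starting point, treat the Neumann problem in convex domains. Such arguments yield integrability or boundedness of $Du$ and weighted $L^2$ bounds on $D^2u$. They do not say how fast $Du$ vanishes at a critical point, and this rate governs all finer regularity. In the plane it is known: by the work of Iwaniec and Manfredi \cite{IM}, made quantitative for $p<2$ in \cite{MSTU}, the slowest rate is $|x|^{\alpha_p}$, where
\begin{equation}\label{planar}
\alpha_p=\frac{p+\sqrt{p^2+12p-12}}{6(p-1)} .
\end{equation}
For $N\ge3$ and $p>2$, the exponent $1/(p-1)$ of the $C^{p'}$ conjecture was reached very recently \cite{Cp}, and it leads to second-order Calder\'on--Zygmund estimates \cite{DKM}. The planar exponent is known to be optimal for $p$ slightly above $2$ \cite{Oh}.

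For $1<p<2$, the $C^1$-threshold conjecture of Behn, Diening and Nowak \cite[Conjecture 1.1(a)]{BDN} predicts that $p$-harmonic functions are of class $C^2$. For scalar equations with $N\geq3$ they prove it when $N=3$, $p\ge4/3$, and when $N=4$, $p\ge200/101$. Estimate \eqref{main2} confirms the prediction at the Dirichlet boundary with no restriction on $p\in(1,2)$ or $N$. We do not prove the conjecture at interior points.

The method replaces the differentiated equation of the Bernstein technique by a maximum principle in two variables. Suppose that $u$ is $p$-harmonic in a half-ball and vanishes on its flat part, and let $\bar y$ be the reflection of $y$ across $\{x_N=0\}$. For $p<2$ we show that
\begin{equation}\label{main3}
u^+(x)\,u^-(y)\le C\,x_N\,y_N\,|x-y|^2\,|x-\bar y|^{2\mu}.
\end{equation}
The left-hand side is zero for the linear solutions $cx_N$. Hence we never subtract an affine function from $u$, an operation which does not preserve the equation. Inequality \eqref{main3} plays the role that the Alt--Caffarelli--Friedman formula and the Friedland--Hayman inequality \cite{ACF,FH} have for the Laplacian.

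The doubling of variables is that of Ishii and Lions \cite{IL}. We phrase it through couplings, as in Lindvall and Rogers \cite{LR}, and we borrow from Andrews and Clutterbuck \cite{AC} the idea of building a two-point barrier from a model in low dimension. The main work is to find the barriers, because the coefficients of the equation at $x$ and at $y$ are different. Our barriers are invariant under translations parallel to the boundary. This confines the computation to a plane, and it is why $N$ does not enter the exponents.

\section{Assumptions and main results}

We write $q=p-1$, $e=e_N$, $\R^N_+=\{x_N>0\}$ and $B_r^+=B_r\cap\R^N_+$. A $p$-subharmonic function is a continuous weak subsolution of $\Delta_pv=0$. Set
\begin{equation}\label{mud}
\mu_p=\min\Big\{\frac14,\ \frac{2-p}{40(p-1)}\Big\}\quad(1<p<2),\qquad
d=\begin{cases}2+\mu_p&\text{ if }1<p<2,\\ 4/3&\text{ if }p\ge2.\end{cases}
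\end{equation}
The regularity results rest on the following product estimate.

\begin{thm}\label{product}
Let $v,w\in C(\overline{B_1^+})$ be $p$-subharmonic in $B_1^+$, with $0\le v,w\le1$, $vw\equiv0$, and $v=w=0$ on $\{x_N=0\}$. There is $C=C(N,p)$ such that for all $x,y\in B^+_{1/2}$
\[
v(x)\,w(y)\le C\,|x-y|^2\times
\begin{cases}
x_N\,y_N\,|x-\bar y|^{2\mu_p}&\text{ if }1<p<2,\\[1mm]
(x_N+y_N)^2\,|x-\bar y|^{-4/3}&\text{ if }p\ge2 .
\end{cases}
\]
\end{thm}

The right-hand side is homogeneous of degree $2d$. Thus, if $v$ and $w$ are nonzero and homogeneous, their degrees add up to at least $2d$. This is an inequality of Friedland--Hayman type on the hemisphere. A Liouville theorem follows as well.

\begin{thm}\label{liouville}
Let $u\in C(\overline{\R^N_+})$ be $p$-harmonic in $\R^N_+$ and vanish on $\{x_N=0\}$. If
\[
\liminf_{R\to\infty}R^{-d}\sup_{B_R^+}|u|=0,
\]
then $u=cx_N$ for some $c\in\R$. For $1<p<2$ this covers all solutions with quadratic growth.
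\end{thm}

We turn to \eqref{ell}. Let $H$ be a Carath\'eodory function with
\begin{equation}\label{H}
|H(x,\xi)|\le L\big(|\xi|^\gamma+|\xi|^p\big),\qquad 0\le\gamma\le p .
\end{equation}
The choice $\gamma=0$ allows any bounded source term.

\begin{thm}\label{kellogg}
Assume \eqref{H} and one of the following:
\begin{itemize}
\item[a)] $1<p<2$ and $0<\alpha<1$;
\item[b)] $p>2$, $0<\alpha<1/3$ and $\alpha(p-1-\gamma)\le1$.
\end{itemize}
Let $\Omega$ be of class $C^{1,\alpha}$, $g\in C^{1,\alpha}(\overline\Omega)$, and let $u$ be a bounded weak solution to \eqref{ell}. Then \eqref{main1} holds, with $C$ depending on $N,p,\alpha,\gamma,L,\Omega$, $\|g\|_{C^{1,\alpha}}$ and $\|u\|_\infty$. In particular $\partial_\nu u\in C^{0,\alpha}(\partial\Omega)$.
\end{thm}

\begin{rem}
In case a) the exponent is that of the data, so it is optimal. In case b), the planar solution of degree $1+\alpha_p$ is odd with respect to a line. It therefore gives a $p$-harmonic function in $\R^N_+$ with zero boundary values. Since $\alpha_p\to1/3$ as $p\to\infty$, neither $1/3$ here nor $4/3$ in Theorem \ref{liouville} can be replaced by a larger number independent of $p$. For a fixed $p$ we do not claim that $d$ is optimal.
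\end{rem}

\begin{thm}\label{second}
Let $1<p<2$, $0<\mu<\mu_p$, and let $\Omega$ be of class $C^{2,\mu}$. Let $u$ be a bounded weak solution to \eqref{ell} with $g=0$ and $H=|\xi|^\gamma+f(x)$, where $0\le\gamma\le p$ and $f\in C^{0,\mu}(\overline\Omega)$. Then \eqref{main2} holds at every $x_0\in\partial\Omega$, with $|M_{x_0}|\le C$, and $M_{x_0}=0$ if $Du(x_0)=0$. The constant depends on $N,p,\mu,\gamma,\Omega$, $\|f\|_{C^{0,\mu}}$ and $\|u\|_\infty$. In particular $\partial_\nu u\in C^{1,\mu}(\partial\Omega)$.
\end{thm}

The evolution problem is
\begin{equation}\label{par}
\begin{cases}
\partial_tu-\Delta_pu=|Du|^\gamma+f(x,t)&\text{ in }Q_T=\Omega\times(0,T),\\
u=0&\text{ on }\partial\Omega\times(0,T).
\end{cases}
\end{equation}

\begin{thm}\label{parabolic}
Let $p,\mu,\gamma,\Omega$ be as in Theorem \ref{second}, let $f\in C^{\mu,\mu/2}(\overline{Q_T})$, and let $\delta>0$. If $u$ is a bounded weak solution to \eqref{par} with $\partial_tu\in L^\infty(Q_T)$, then $u(\cdot,t)$ satisfies the conclusions of Theorem \ref{second} uniformly for $t\in(\delta,T)$.

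For the Cauchy--Dirichlet problem for $\partial_tu=\Delta_pu$ with zero lateral values, this holds for every initial datum $u_0\in L^\infty(\Omega)$, with no assumption on $\partial_tu$.
\end{thm}

As $p\to1$ the planar exponent $\alpha_p$ tends to infinity, while $d$ stays bounded. The last result shows that any exponent independent of $N$ must stay bounded.

\begin{thm}\label{example}
Let $1<p<2$ and $\eps>0$. For all large $N$ there is a sign-changing $p$-harmonic function in $\R^N_+$ which vanishes on $\{x_N=0\}$ and is homogeneous of degree less than $3+\eps$.
\end{thm}

\begin{rem}
For every $p\in(1,2)$, the best exponent in Theorem \ref{liouville} that is valid in all dimensions thus lies in $[2+\mu_p,3]$. Since $1+\alpha_p>3$ for $p<13/10$, in this range planar solutions do not determine the order of vanishing at the boundary in high dimension.
\end{rem}

\begin{rem}
The Dirichlet condition is essential to our argument. A function of $x_1,\dots,x_{N-1}$ satisfies the Neumann condition on $\{x_N=0\}$, so the Neumann version of Theorem \ref{second} contains the interior conjecture in dimension $N-1$.
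\end{rem}

\section{Preliminary estimates via a two-point inequality}

In this section and the next, $c$ and $C$ denote positive constants depending only on $N$ and $p$. For a symmetric matrix $Z$ we write $Z[h]=Zh\cdot h$. For a unit vector $\nu$ let
\[
A_\nu=I+(p-2)\,\nu\otimes\nu .
\]
A \emph{coupling} of the unit vectors $\nu_1,\nu_2$ is a nonnegative symmetric $2N\times2N$ matrix $\cC$ with diagonal blocks $A_{\nu_1}$ and $A_{\nu_2}$. Its off-diagonal block can be any matrix
\begin{equation}\label{block}
A_{\nu_1}^{1/2}\,O\,A_{\nu_2}^{1/2}\qquad\text{with operator norm }\|O\|\le1 .
\end{equation}
For a function $\varphi(x,y)$ of class $C^2$ we set
\[
\cQ\varphi(\nu_1,\nu_2)=q|D\varphi|^2+\min_{\cC}\Tr(\cC D^2\varphi),
\]
where the derivatives are taken in all $2N$ variables and $\cC$ ranges over the couplings of $\nu_1,\nu_2$. By \eqref{block}, this quantity is continuous in $(D\varphi,D^2\varphi,\nu_1,\nu_2)$. It is even in each $\nu_i$. We call $(\nu_1,\nu_2)$ \emph{adapted} to $\varphi$ at a point if $D_x\varphi\in\R\nu_1$ and $D_y\varphi\in\R\nu_2$ there.

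\begin{lemma}\label{twopoint}
Let $v$ and $w$ be positive and $p$-subharmonic near $x_0$ and $y_0$ respectively, and let $\varphi\in C^2$. If $\log v(x)+\log w(y)-\varphi(x,y)$ has a local maximum at $(x_0,y_0)$, then at that point $\cQ\varphi(\nu_1,\nu_2)\ge0$ for some adapted pair.
\end{lemma}

\begin{proof}
We first recall the viscosity inequality, cf.\ \cite{JLM}. If $\psi\in C^2$ touches $v$ from above at a point $z$, then $\Tr(A_\nu D^2\psi(z))\ge0$ for some unit $\nu$ with $D\psi(z)\in\R\nu$.

Indeed, suppose not. After adding a small multiple of $|x-z|^2$ to $\psi$, the inequality still fails, the contact is strict, and $D^2\psi(z)$ is invertible. Then $D\psi\ne0$ and $\Delta_p\psi<0$ in a punctured ball around $z$. The flux of $\psi$ is bounded and $N\ge2$, so $\psi$ is a weak supersolution in the whole ball. Comparison of $v$ with $\psi$ minus a small constant gives a contradiction.

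Writing $\psi=e^\phi$ and taking limits, we find that each $(\xi,X)$ in the closed second-order superjet of $\log v$ satisfies $\Tr(A_\nu X)+q|\xi|^2\ge0$ for some unit $\nu$ with $\xi\in\R\nu$. The same holds for $\log w$.

By the theorem on sums \cite[Theorem 3.2]{CIL}, for each $\eps>0$ there are elements $(D_x\varphi,X)$ and $(D_y\varphi,Y)$ of these closed superjets with $\mathrm{diag}(X,Y)\le D^2\varphi+\eps I$. Take the trace against any coupling of the two corresponding unit vectors. This gives $\cQ\varphi(\nu_1,\nu_2)\ge-C\eps$ for an adapted pair, and we let $\eps\to0$.
\end{proof}

For distinct $x,y\in\R^N_+$ we use the notation
\[
s=\frac{|x-y|}2,\qquad n=\frac{x-y}{|x-y|},\qquad t_1=x_N,\qquad t_2=y_N,\qquad t=\frac{t_1+t_2}2,\qquad \sigma=n\cdot e=\frac{t_1-t_2}{2s}.
\]
The barrier is $\Lambda=2\log\Phi$, where
\begin{equation}\label{Phi}
\Phi(x,y)=\begin{cases}
s\,\sqrt{t_1t_2}\,(s^2+t_1t_2)^{\mu_p/2}&\text{ if }1<p<2,\\[1mm]
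(t+s)^{4/3}-|t-s|^{4/3}&\text{ if }p\ge2.
\end{cases}
\end{equation}
The function $\Phi$ is homogeneous of degree $d$. We have $4(s^2+t_1t_2)=|x-\bar y|^2$, and the second expression in \eqref{Phi} is comparable to $st(s+t)^{-2/3}$. Hence $\Phi^2$ is comparable to the right-hand side in Theorem \ref{product}. Put $g_1=D_x\Lambda$ and $g_2=D_y\Lambda$. By symmetry we always suppose $t_1\ge t_2$, so that $\sigma\ge0$.

The computations reduce to a plane as follows. Let $\Pi$ be a two-dimensional subspace containing $e,n,\nu_1,\nu_2$, and let $\{\omega_j\}$ be an orthonormal basis of $\Pi^\perp$. If $\cC_\Pi$ is a coupling of the restrictions of $A_{\nu_1},A_{\nu_2}$ to $\Pi$, then
\[
\cC=\cC_\Pi+\sum_j(\omega_j,\omega_j)\otimes(\omega_j,\omega_j)
\]
is a coupling. Since $\Lambda(x+r\omega_j,y+r\omega_j)$ does not depend on $r$, the sum contributes nothing to $\Tr(\cC D^2\Lambda)$. It remains to choose $\cC_\Pi$. We fix a unit vector $n^\perp\in\Pi$, orthogonal to $n$, such that $e=\sigma n+\sqrt{1-\sigma^2}\,n^\perp$. For $h=(h_1,h_2)\in\R^{2N}$ we write
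\[
X=\tfrac12\,n\cdot(h_1-h_2),\qquad Y^2=\tfrac14|h_1-h_2|^2-X^2 .
\]
The first and second derivatives of $s$ along $h$ are then $X$ and $Y^2/s$.

\begin{prop}\label{sing}
Let $1<p<2$. Then $\cQ\Lambda(\nu_1,\nu_2)\le0$ for all adapted pairs, with strict inequality when $\sigma=1$.
\end{prop}

\begin{proof}
By scaling let $s=1$, so that $t_1-t_2=2\sigma$. Write $\mu=\mu_p$ and
\[
\theta=\frac1{1+t_1t_2},\qquad a=1+\mu\theta,\qquad b=1+\mu(1-\theta),\qquad T_i=\frac{e\cdot h_i}{t_i}.
\]
Note that $1\le a,b\le5/4$. We regard $\Lambda$ as a function of $\log s$ and $\frac12\log(t_1t_2)$ and apply the chain rule:
\begin{gather}
g_1=an+\frac b{t_1}e,\qquad g_2=-an+\frac b{t_2}e,\label{grad1}\\
D^2\Lambda[h]=2a(Y^2-X^2)-b(T_1^2+T_2^2)+4\mu\theta(1-\theta)\Big(X-\frac{T_1+T_2}2\Big)^2 .\label{hess1}
\end{gather}
Here $g_1\neq0$, and $g_2=0$ can happen only if $n=e$. So a plane $\Pi$ as above exists for every adapted pair.

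Let $\tau_i\in\Pi$ be unit vectors with $\tau_i\perp\nu_i$ and $\tau_i\cdot n^\perp\ge0$. On $\Pi$ we have $A_{\nu_i}=qI+(1-q)\tau_i\otimes\tau_i$, with $0<q<1$. We may therefore take
\[
\cC_\Pi=q\big(h'\otimes h'+h''\otimes h''\big)+(1-q)\,\tau\otimes\tau,\qquad h'=(n,-n),\quad h''=(n^\perp,n^\perp),\quad\tau=(\tau_1,\tau_2).
\]
It follows that $\cQ\Lambda\le q\,\mathrm{(I)}+(1-q)\,\mathrm{(II)}$, where
\[
\mathrm{(I)}=|D\Lambda|^2+D^2\Lambda[h']+D^2\Lambda[h''],\qquad \mathrm{(II)}=D^2\Lambda[\tau].
\]

\emph{The term} (I). Put $m=1/(t_1t_2)=\theta/(1-\theta)$ and $z=\sigma^2m$. Then $t_1^{-2}+t_2^{-2}=2m(1+2z)$ and
\[
|D\Lambda|^2=2a^2+2b^2m(1+2z)-4abz .
\]
We have $(X,Y)=(1,0)$ for $h'$ and $(X,Y)=(0,0)$ for $h''$. The values of the last square in \eqref{hess1} at $h'$ and $h''$ add up to
\[
(1+z)^2+(1-\sigma^2)m(1+z)=\frac{1+z}{1-\theta}.
\]
Using $a-1=(b-1)m=\mu\theta$ we obtain
\begin{align*}
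\mathrm{(I)}&=2a(a-1)+2b(b-1)m(1+2z)-4abz+4\mu\theta(1+z)\\
&=2\mu(4+\mu)\theta-4z(b-\mu\theta)\ \le\ \theta\Big(\frac{17}2\mu-3\sigma^2\Big).
\end{align*}

\emph{The term} (II). Let $\beta_1=n\cdot\tau_1$ and $\beta_2=-n\cdot\tau_2$. From $g_i\cdot\tau_i=0$ we get $T_i=-a\beta_i/b$. Moreover
\[
X=\frac{\beta_1+\beta_2}2,\qquad 4Y^2=\Big(\sqrt{1-\beta_1^2}-\sqrt{1-\beta_2^2}\Big)^2\le\beta_1^2+\beta_2^2 .
\]
The last term in \eqref{hess1} equals $4\mu\theta(1-\theta)(1+a/b)^2X^2$, which is at most $\frac{81}{64}X^2\le2aX^2$. Therefore
\[
\mathrm{(II)}\le-a\Big(\frac ab-\frac12\Big)(\beta_1^2+\beta_2^2)\le-\frac3{10}\beta_2^2 .
\]
If $\sigma<1$, then $0<|g_2|^2\le a^2+b^2t_2^{-2}$. Since $t_2^2\le t_1t_2=(1-\theta)/\theta$,
\[
\beta_2^2=\frac{b^2(1-\sigma^2)}{t_2^2|g_2|^2}\ge\frac{b^2\theta(1-\sigma^2)}{a^2(1-\theta)+b^2\theta}=\frac{b^2\theta(1-\sigma^2)}{1+(4\mu+\mu^2)\theta(1-\theta)}\ge\frac{64}{81}\theta(1-\sigma^2).
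\]
Thus $\mathrm{(II)}\le-\frac29\theta(1-\sigma^2)$, and this is also true for $\sigma=1$. Altogether
\[
\cQ\Lambda\le\theta\Big[q\Big(\frac{17}2\mu-3\sigma^2\Big)-\frac29(1-q)(1-\sigma^2)\Big].
\]
The bracket is affine in $\sigma^2$. It is negative at $\sigma=0$ because $q\mu\le(1-q)/40$, and at $\sigma=1$ because $\mu\le1/4$.
\end{proof}

For $p\ge2$ the barrier is built from Aronsson's function $U(s,t)=(t+s)^{4/3}-|t-s|^{4/3}$, which satisfies $D^2U[DU]=0$ for $s\neq t$ \cite{Ar}.

\begin{prop}\label{deg}
Let $p\ge2$. At every point with $s\ne t$ we have $g_1,g_2\neq0$, and $\cQ\Lambda(\nu_1,\nu_2)\le0$ for $\nu_i=g_i/|g_i|$.
\end{prop}

\begin{proof}
Let $F=\log U$. By scaling we may assume that $\ell:=DF(s,t)=(A,B)$ is a unit vector. Note that $A,B>0$. Put $\ell^\perp=(-B,A)$ and $E=A^2-B^2$, which is nonzero since $s\ne t$. Differentiating $U$ gives
\begin{equation}\label{st}
a:=sA=\frac{1+2A^2}3,\qquad tB=\frac{1+2B^2}3 .
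\end{equation}
Hence the vector $P=(s,t)$ has components $\ell\cdot P=4/3$ and $\ell^\perp\cdot P=E/(3AB)\neq0$. Homogeneity gives $(D^2F)P=-\ell$, and the equation for $U$ gives $D^2F[\ell]=-1$. These relations determine the Hessian:
\begin{equation}\label{hessF}
-D^2F[V]=\frac34(\ell\cdot V)^2+\frac14\Big(\ell\cdot V-\frac{4AB}E\,\ell^\perp\cdot V\Big)^2 .
\end{equation}
For $\Lambda=2F(s,t)$ it follows that
\begin{equation}\label{hess2}
g_1=An+Be,\quad g_2=-An+Be,\quad \tfrac12D^2\Lambda[h]=D^2F[V]+\frac{A^2}aY^2,\quad V=\Big(X,\ e\cdot\frac{h_1+h_2}2\Big).
\end{equation}
Define $\phi\in[0,\pi/4)$ by $\sin2\phi=2AB\sigma$, and set $\zeta=\sin^2\phi$ and $\kappa=\cos2\phi=1-2\zeta$. Then $|g_1|=\cos\phi+\sin\phi$, $|g_2|=\cos\phi-\sin\phi>0$, and
\begin{equation}\label{ids}
\zeta(1-\zeta)=\sigma^2A^2B^2,\qquad(A^2-\zeta)(B^2-\zeta)=(1-\sigma^2)A^2B^2,\qquad\zeta\le\min\{A^2,B^2\}.
\end{equation}
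The unit vectors
\[
\tau_1=\frac{-B\sqrt{1-\sigma^2}\,n+(A+B\sigma)n^\perp}{|g_1|},\qquad
\tau_2=\frac{B\sqrt{1-\sigma^2}\,n+(A-B\sigma)n^\perp}{|g_2|}
\]
are orthogonal to $\nu_1$ and $\nu_2$ respectively. With $\nu=(\nu_1,\nu_2)$ and $\tau=(\tau_1,\tau_2)$ we take $\cC_\Pi=q\,\nu\otimes\nu+\tau\otimes\tau$. Since $|D\Lambda|^2=2$,
\[
\tfrac12\cQ\Lambda\le q\,\mathrm{(I)}+\mathrm{(II)},\qquad \mathrm{(I)}=1+\tfrac12D^2\Lambda[\nu],\qquad\mathrm{(II)}=\tfrac12D^2\Lambda[\tau].
\]
As $q\ge1$, it suffices to prove that $\mathrm{(I)}\le0$ and $\mathrm{(I)}+\mathrm{(II)}\le0$.

For $h=\nu$ we have
\[
\frac{h_1-h_2}2=\frac{A\cos\phi\,n-B\sin\phi\,e}\kappa,\qquad \frac{h_1+h_2}2=\frac{B\cos\phi\,e-A\sin\phi\,n}\kappa .
\]
Hence $\ell\cdot V=\cos\phi$, $\ell^\perp\cdot V=-E\sigma\sin\phi/\kappa$ and $Y^2=B^2\zeta(1-\sigma^2)/\kappa^2$. The second square in \eqref{hessF} equals $(1-\zeta)(1+2\zeta)^2/\kappa^2$, and $(1+2\zeta)^2=\kappa^2+8\zeta$. Therefore
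\[
\mathrm{(I)}=\frac\zeta{\kappa^2}\Big[\kappa^2-\kappa-1+\frac{(A^2-\zeta)(B^2-\zeta)}a\Big].
\]
This is nonpositive, because $\kappa^2\le\kappa$ and $A^2B^2/a\le3/4$.

For $h=\tau$ we have $V=\kappa^{-1}\sqrt{1-\sigma^2}\cos\phi\;\ell^\perp$ and $A^2Y^2=\zeta(B^2-\zeta)^2/\kappa^2$. Thus
\[
\mathrm{(II)}=\frac{\zeta(B^2-\zeta)^2}{a\kappa^2}-\frac{4A^2B^2(1-\sigma^2)(1-\zeta)}{E^2\kappa^2}.
\]
We add the two expressions, using $(A^2-\zeta)+(B^2-\zeta)=\kappa$. By \eqref{ids} and the inequalities $(B^2-\zeta)\kappa\le B^2(1-\zeta)^2$ and $\kappa^2-\kappa-1\le-(1-\zeta)^2$, we get
\[
\kappa^2\big(\mathrm{(I)}+\mathrm{(II)}\big)\le A^2B^2(1-\zeta)\Big[\sigma^2\,\frac{2-5A^2}{1+2A^2}-\frac{4(1-\sigma^2)}{E^2}\Big].
\]
If $A^2\ge2/5$ or $\sigma=0$ we are done. Otherwise we use that $y$ lies in the half-space, which means $\sigma<t/s$. By \eqref{st},
\[
\frac{1-\sigma^2}{\sigma^2}\ge\frac{s^2}{t^2}-1=\frac{|E|^3}{A^2(1+2B^2)^2}\ge\frac{E^2(1-2A^2)}{9A^2}.
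\]
So the bracket is nonpositive provided $9A^2(2-5A^2)\le4(1-4A^4)$. This is the inequality $29A^4-18A^2+4\ge0$, which holds because the discriminant is negative.
\end{proof}

A cut-off function will perturb the directions $\nu_i$. The next lemma records the two propositions in a form that is stable under such a perturbation.

\begin{lemma}\label{alt}
Let $k_i=s^{-1}+t_i^{-1}$ if $p<2$, and $k_1=k_2=s^{-1}+t^{-1}$ if $p\ge2$. Put $k=k_1+k_2$. Then $\Phi\ge k^{-d}$ and $|D\Lambda|\le Ck$. At each pair $(x,y)$ one of the following holds.
\begin{itemize}
\item[(i)] $\Lambda$ is smooth near $(x,y)$, $|g_i|\ge ck_i$, the $(i,j)$ block of $D^2\Lambda$ is bounded by $Ck_ik_j$, and $\cQ\Lambda(g_1/|g_1|,g_2/|g_2|)\le0$.
\item[(ii)] $\Lambda$ is touched from above at $(x,y)$ by a smooth function $\widetilde\Lambda$ such that $\cQ\widetilde\Lambda(\nu_1,\nu_2)\le-ck^2$ whenever $\mathrm{dist}(g_i,\R\nu_i)\le ck$ for $i=1,2$.
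\end{itemize}
\end{lemma}

\begin{proof}
The bounds on $\Phi$ and $D\Lambda$ follow from \eqref{Phi}. The statement is invariant under scaling, so let $s=1$.

Let $p<2$. The bound on $D^2\Lambda$ follows from \eqref{hess1}, and $|g_1|\ge ck_1$ follows from \eqref{grad1} and $\sigma\ge0$. Given a small $\eps>0$, Proposition \ref{sing} shows that (i) holds where $|g_2|\ge\eps k_2$. Where $|g_2|\le\eps k_2$ we have $1/2\le t_2\le2$, so these pairs form a compact set up to horizontal translations. On its subset $\{g_2=0\}$ we have $\sigma=1$. There, by Proposition \ref{sing}, $\cQ\Lambda(\nu_1,\nu_2)<0$ for $\nu_1\parallel g_1$ and for every $\nu_2$. By compactness and continuity, (ii) holds with $\widetilde\Lambda=\Lambda$ if $\eps$ and $c$ are small enough.

Let $p\ge2$. Where $|t-1|\ge\eps$, the number $|E|$ is bounded away from zero, and so is $\kappa\ge|E|$. Also $|DF|$ is comparable to $k$. Then (i) follows from \eqref{hessF}, \eqref{hess2} and Proposition \ref{deg}.

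Suppose now that $|t-1|<\eps$. The function $|r|^{4/3}$ is touched from below at $r=t-1$ by a parabola with second derivative at least $c\eps^{-2/3}$. Substituting this parabola in \eqref{Phi} gives a smooth $\widetilde\Lambda$ which touches $\Lambda$ from above and satisfies
\[
D^2\widetilde\Lambda\le CI-c\eps^{-2/3}\,D(t-s)\otimes D(t-s).
\]
Here $|D(t-s)|^2=\frac14(|e-n|^2+|e+n|^2)=1$. The coupling $\mathrm{diag}(A_{\nu_1},A_{\nu_2})\ge I$ yields $\cQ\widetilde\Lambda\le C-c\eps^{-2/3}$ for all $\nu_1,\nu_2$. For small $\eps$ this is (ii).
\end{proof}

\section{The product estimate and the Liouville theorem}

\begin{proof}[Proof of Theorem \ref{product}]
It is enough to prove the estimate for $(v-\delta)^+$ and $(w-\delta)^+$ with a constant independent of $\delta>0$. We may thus assume that $v$ and $w$ are nonzero and have disjoint compact supports in $\overline{B_1}\cap\R^N_+$.

Let $\eta(x)=-9\log(1-|x|^2)$ and $\chi(r)=r-c_0e^{r/(4d)}$. Since $\Lambda$ is bounded above on $B_1^+\times B_1^+$, we can fix $c_0>0$ such that $\frac12\le\chi'(\Lambda)\le1$ there. By Lemma \ref{alt},
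\begin{equation}\label{gain}
|\chi(\Lambda)-\Lambda|\le C,\qquad 1-\chi'(\Lambda)=\frac{c_0}{4d}\Phi^{1/(2d)}\ge ck^{-1/2}.
\end{equation}
The function
\[
G(x,y)=\log v(x)+\log w(y)-\chi(\Lambda(x,y))-\eta(x)-\eta(y)
\]
attains its maximum at a pair of distinct points $x_0,y_0\in B_1^+$ with $v(x_0)w(y_0)>0$. From now on everything is evaluated at this pair. Put $\rho=\min\{1-|x_0|^2,1-|y_0|^2\}$. We claim that
\begin{equation}\label{claim}
k\le C\rho^{-2}.
\end{equation}

Let $\widetilde\Lambda$ be as in Lemma \ref{alt}, with $\widetilde\Lambda=\Lambda$ in case (i). Apply Lemma \ref{twopoint} to $\varphi=\chi(\widetilde\Lambda)+\eta(x)+\eta(y)$. The resulting adapted pair satisfies
\begin{equation}\label{dist}
\mathrm{dist}(g_i,\R\nu_i)\le C/\rho .
\end{equation}
Since $\chi''\le0$,
\begin{equation}\label{ineq}
0\le\cQ\varphi(\nu_1,\nu_2)\le\chi'\,\cQ\widetilde\Lambda(\nu_1,\nu_2)-q\chi'(1-\chi')|D\Lambda|^2+C\big(k\rho^{-1}+\rho^{-2}\big).
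\end{equation}

In case (ii), either $k\le C/\rho$, or \eqref{dist} gives $\cQ\widetilde\Lambda(\nu_1,\nu_2)\le-ck^2$. In the latter event \eqref{ineq} again yields $k\le C/\rho$.

In case (i), after changing the signs of the $\nu_i$ if necessary, \eqref{dist} gives $|\nu_i-g_i/|g_i||\le C/(\rho k_i)$. We keep the matrix $O$ in \eqref{block} fixed and use the bounds on the blocks of $D^2\Lambda$. This gives
\[
\cQ\Lambda(\nu_1,\nu_2)\le\cQ\Lambda\Big(\frac{g_1}{|g_1|},\frac{g_2}{|g_2|}\Big)+C\sum_{i,j}\frac{k_ik_j}{\rho k_i}\le\frac{Ck}\rho .
\]
By \eqref{gain} and \eqref{ineq} we get $ck^{3/2}\le C(k\rho^{-1}+\rho^{-2})$. This proves \eqref{claim}.

Consequently $\Lambda\ge-2d\log k\ge4d\log\rho-C$. Since $v,w\le1$ and $4d\le9$,
\[
\max G\le C+(9-4d)\log\rho\le C .
\]
On $B^+_{1/2}\times B^+_{1/2}$ this reads $v(x)w(y)\le C\Phi(x,y)^2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
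Let $S_R=\sup_{B_R^+}|u|$, which we may assume positive. Apply Theorem \ref{product} to $u^\pm(R\,\cdot)/S_R$. For fixed $x\neq y$ and large $R$ we obtain
\[
u^+(x)u^-(y)\le C(R^{-d}S_R)^2\,\Phi(x,y)^2 .
\]
Hence $u$ does not change sign, say $u\ge0$. If $u\not\equiv0$, it is positive in $\R^N_+$. The scale-invariant boundary Harnack inequality \cite{AKSZ} then says that $u/x_N$ is comparable to a constant in $\R^N_+$. So the odd extension of $u$ is an entire $p$-harmonic function with linear growth. The interior $C^{1,\alpha_0}$ estimate on $B_R$, with $R\to\infty$, shows that it is affine.
\end{proof}

\section{Boundary estimates for equations with gradient terms}

We use Lieberman's theorem \cite[Theorem 1]{Lie} in two forms. Globally, a bounded weak solution of \eqref{ell} under \eqref{H}, with $\partial\Omega$ and $g$ of class $C^{1,\alpha}$, is bounded in $C^{1,\alpha_0}(\overline\Omega)$ in terms of the data and $\|u\|_\infty$, for some $\alpha_0\in(0,\alpha]$. In particular
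\begin{equation}\label{rhs}
|Du|\le C\qquad\text{and}\qquad|\Delta_pu|\le C|Du|^\gamma .
\end{equation}
Locally, let $0\in\partial\Omega$ and let $\Omega\cap B_2$ be the region above a graph. If $v$ and $\Delta_pv$ are bounded there, and the graph and the boundary values of $v$ on it are bounded in $C^{1,\alpha}$, then $v$ is bounded in $C^{1,\alpha_0}(\overline\Omega\cap B_1)$. In this section constants may depend on all the data.

\begin{lemma}\label{growth}
Let $u$ be a bounded weak solution to \eqref{ell} under \eqref{H}, with $\partial\Omega$ and $g$ of class $C^{1,\alpha}$. Let $0<\beta<d-1$ satisfy $\beta(p-1-\gamma)\le1$, and assume that $\beta\le\alpha$ or $g=0$. Then
\[
\sup_{\Omega\cap B_r(x_0)}|Du|\le C\big(|Du(x_0)|+r^\beta\big)\qquad\text{for all }x_0\in\partial\Omega,\ r>0 .
\]
\end{lemma}

\begin{proof}
Suppose not. Then there are solutions $u_j$ with uniformly bounded data, points $x_j\in\partial\Omega$ and numbers $\delta_j>0$ such that
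\[
K_j=\max_{r>0}\frac{\sup_{\Omega\cap B_r(x_j)}|Du_j|}{|Du_j(x_j)|+\delta_j+r^\beta}\longrightarrow\infty .
\]
Let the maximum be attained at $r_j$, and let $S_j$ be the corresponding numerator. Since $K_jr_j^\beta\le S_j\le C$, we have $r_j\to0$. The functions
\[
v_j(x)=\frac{u_j(x_j+r_jx)-u_j(x_j)}{r_jS_j},\qquad x\in\Omega_j=\frac{\Omega-x_j}{r_j},
\]
satisfy
\[
|Dv_j(0)|\le K_j^{-1},\qquad\sup_{\Omega_j\cap B_1}|Dv_j|=1,\qquad\sup_{\Omega_j\cap B_R}|Dv_j|\le R^\beta\quad\text{for }R\ge1 .
\]

By \eqref{rhs}, $|\Delta_pv_j|\le C_R\,r_jS_j^{1+\gamma-p}$ in $\Omega_j\cap B_R$. This tends to zero. Indeed, $r_jS_j^{1+\gamma-p}$ is at most $Cr_j$ if $\gamma\ge p-1$, and at most $K_j^{1+\gamma-p}\,r_j^{1-\beta(p-1-\gamma)}$ otherwise.

After rotations, $\partial\Omega_j$ converges to $\{x_N=0\}$ locally in $C^{1,\alpha}$. The boundary values of $v_j$, read as functions of the graph variable, tend to zero locally in $C^{1,\alpha}$. This is trivial if $g=0$. If $\beta\le\alpha$, their gradient is at most $K_j^{-1}$ at the origin, and its H\"older seminorm is at most $Cr_j^\alpha/S_j\le C/K_j$.

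By the local form of Lieberman's estimate, a subsequence converges locally in $C^1$, up to the boundary, to a $p$-harmonic function $v$ in $\R^N_+$. The limit vanishes on $\{x_N=0\}$ and grows at most like $|x|^{1+\beta}$, with $1+\beta<d$. By Theorem \ref{liouville} it is linear. This is incompatible with $Dv(0)=0$ and $\sup_{B_1^+}|Dv|=1$.
\end{proof}

Lemma \ref{growth} identifies the scale below which the equation is uniformly elliptic. Under its assumptions, fix $x_0\in\partial\Omega$ with $\lambda=|Du(x_0)|>0$ and set
\begin{equation}\label{resc}
\rho=\lambda^{1/\beta},\qquad v(x)=\frac{u(x_0+\rho x)-u(x_0)}{\rho\lambda},\qquad\Omega'=\frac{\Omega-x_0}\rho,\qquad\xi=Dv(0).
\end{equation}
Then $\rho\le C$ and $|\xi|=1$. In $\Omega'\cap B_2$ we have $|Dv|\le C$ and $|\Delta_pv|\le C\rho^{1-\beta(p-1-\gamma)}\le C$. The rescaled boundary and boundary values are bounded in $C^{1,\alpha}$. Hence there is $c_1>0$, depending only on the data, such that
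\begin{equation}\label{nondeg}
\|v\|_{C^{1,\alpha_0}(\overline{\Omega'}\cap B_{c_1})}\le C,\qquad|Dv-\xi|\le\tfrac12\quad\text{in }\Omega'\cap B_{c_1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{kellogg}]
In both cases Lemma \ref{growth} applies with $\beta=\alpha$. It gives \eqref{main1} if $Du(x_0)=0$. If $Du(x_0)\ne0$, it gives \eqref{main1} for $|x-x_0|\ge c_1\rho$. It remains to prove that $w=v-\xi\cdot x$ satisfies
\begin{equation}\label{lin}
\sup_{\Omega'\cap B_r}|Dw|\le Cr^\alpha\qquad\text{for }r\le c_1 .
\end{equation}
Let $a(z)=|z|^{p-2}z$ and $\mathcal B(x)=\int_0^1Da(\xi+\vartheta Dw(x))\,d\vartheta$. By \eqref{nondeg}, $\mathcal B$ is symmetric, uniformly elliptic and bounded in $C^{0,\alpha_0}$. Moreover $\mathrm{div}(\mathcal BDw)=\Delta_pv$ is bounded, $Dw(0)=0$, and the boundary values of $w$ are bounded in $C^{1,\alpha}$.

If \eqref{lin} fails along a sequence, we repeat the blow-up of Lemma \ref{growth} for $w$, with $\beta=\alpha$ and radii $r\le c_1$. The rescaled right-hand sides are at most $Cr_j^{1-\alpha}/K_j$, and the rescaled boundary values tend to zero as before. Compactness now comes from the linear $C^{1,\alpha_0}$ estimate \cite[Corollary 8.36]{GT}.

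The limit solves an equation with constant coefficients in a half-space. It vanishes on the boundary and grows at most like $|x|^{1+\alpha}$, with $\alpha<1$. By a linear change of variables and odd reflection, it is linear. As before, its gradient vanishes at the origin but not identically, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
The nonlinearity satisfies \eqref{H} with exponent $0$ in place of $\gamma$. Take $\beta=1+\mu$. By \eqref{mud} we have $\beta<d-1$ and $\beta(p-1)<1$, so Lemma \ref{growth} applies. If $Du(x_0)=0$, it gives \eqref{main2} with $M_{x_0}=0$.

Otherwise consider \eqref{resc}. By \eqref{nondeg} and interior regularity, $v$ solves
\[
-|Dv|^{p-2}\Tr\big(A_{Dv/|Dv|}D^2v\big)=\rho^{1-\beta(p-1)}\big(\lambda^\gamma|Dv|^\gamma+f(x_0+\rho x)\big)\qquad\text{in }\Omega'\cap B_{c_1}.
\]
This equation is uniformly elliptic, with H\"older continuous coefficients and right-hand side. Also $v=0$ on $\partial\Omega'$, which is bounded in $C^{2,\mu}$. The boundary Schauder estimates \cite[Corollary 6.7 and Lemma 6.18]{GT} show first that $Dv$ is Lipschitz in a smaller ball, and then that $\|v\|_{C^{2,\mu}(\overline{\Omega'}\cap B_{c_1/4})}\le C$.

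Set $M_{x_0}=\rho^\mu D^2v(0)$. Taylor's formula gives \eqref{main2} for $r=|x-x_0|\le c_1\rho/4$. For larger $r$, Lemma \ref{growth} bounds the left-hand side of \eqref{main2} by $C(\rho^{1+\mu}+r^{1+\mu}+\rho^\mu r)\le Cr^{1+\mu}$.

Finally, the expansion is uniform in $x_0$. Hence $Du|_{\partial\Omega}\in C^{1,\mu}(\partial\Omega)$, and the same holds for $\partial_\nu u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{parabolic}]
For a.e.\ $t$, the slice $u(\cdot,t)$ solves a problem \eqref{ell} with $g=0$ and $|H|\le C(1+|\xi|^p)$. The slices are therefore bounded in $C^{1,\alpha_0}(\overline\Omega)$ and satisfy $|\Delta_pu(\cdot,t)|\le C$. Since $u$ is Lipschitz in time, this holds for every $t$. So Lemma \ref{growth} applies to all slices, with $\beta=1+\mu$. As in the previous proof, we only need a $C^{2,\mu}$ bound at the scale $\rho$ around a lateral point $(x_0,t_0)$ with $t_0>\delta$ and $\lambda=|Du(x_0,t_0)|>0$.

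Put
\[
v(x,t)=\frac{u(x_0+\rho x,\ t_0+\rho^2\lambda^{2-p}t)}{\rho\lambda},\qquad\rho=\lambda^{1/\beta}.
\]
This function is defined for $-c\delta\le t\le0$, and $|\partial_tv|\le C\rho\lambda^{1-p}\le C$. It is bounded in $\Omega'\cap B_2$ at $t=0$, hence for all these times. By the local elliptic estimate, its slices are bounded in $C^{1,\alpha_0}$ near the origin. Interpolation with the bound on $\partial_tv$ shows that $Dv$ is also H\"older continuous in time.

Thus $|Dv-Dv(0,0)|\le1/2$ in a backward cylinder of fixed size. There the equation for $v$ is uniformly parabolic with H\"older coefficients. Two applications of the parabolic boundary Schauder estimates \cite[Chapter IV]{LSU} give the required bound for $v(\cdot,0)$.

The equation $\partial_tu=\Delta_pu$ is the case $\gamma=0$, $f=-1$ of \eqref{par}. Here we use the argument of B\'enilan and Crandall \cite{BC}. The function $\vartheta^{1/(p-2)}u(x,\vartheta t)$ is again a solution. The $L^\infty$ contraction property, with $\vartheta\to1$, gives
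\[
\|\partial_tu(t)\|_\infty\le\frac{2\|u_0\|_\infty}{(2-p)t}.
\]
The first part then applies on $\Omega\times(\delta/2,T)$.
\end{proof}

\section{Existence of slowly growing solutions in high dimension}

Axially symmetric homogeneous solutions are classical, see \cite{Ve}. The point here is the asymptotic value of their degree.

\begin{proof}[Proof of Theorem \ref{example}]
We look for $u=|x|^m\psi(\vartheta)$, where $x_N=|x|\sin\vartheta$ and $m\in[1,3+\eps]$. Write $m\psi=W\sin\omega$ and $\psi'=W\cos\omega$, with $W>0$. For $0\le\vartheta<\pi/2$, the equation $\Delta_pu=0$ becomes the system
\begin{gather*}
q\frac{W'}W\cos\omega-\omega'\sin\omega=(N-2)\tan\vartheta\cos\omega-(qm+N-p)\sin\omega,\\
\frac{W'}W\sin\omega+\omega'\cos\omega=m\cos\omega .
\end{gather*}
It determines $W$ by a quadrature once $\omega=\omega_m$ solves
\begin{equation}\label{ode}
\omega'=\frac{qm+(N-p)\sin^2\omega-(N-2)\tan\vartheta\,\sin\omega\cos\omega}{q\cos^2\omega+\sin^2\omega},\qquad\omega(0)=0 .
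\end{equation}
For $m=1$ the solution is $\omega=\vartheta$.

We claim that for $m=3+\eps$ and large $N$ the solution exceeds $3\pi/2$. Put $r=\sqrt N\vartheta$, and define $\tilde\omega$, in the same quadrant as $\omega$, by $\tan\tilde\omega=\sqrt N\tan\omega$. As $N\to\infty$, uniformly for bounded $r$,
\[
\frac{d\tilde\omega}{dr}=\frac{\cos^2\tilde\omega+N^{-1}\sin^2\tilde\omega}{q\cos^2\tilde\omega+N^{-1}\sin^2\tilde\omega}\Big(qm\cos^2\tilde\omega+\sin^2\tilde\omega-r\sin\tilde\omega\cos\tilde\omega+o(1)\Big).
\]
The first factor lies in $[1,1/q]$ and tends to $1/q$ uniformly away from $\{\cos\tilde\omega=0\}$. Near that set the second factor is at least $1/2$, so a thin neighborhood of it is crossed in a short time. Hence $\tilde\omega$ converges locally uniformly to the solution of the limit equation. That solution is given by $\tan\tilde\omega=my/y'$, where
\[
qy''-ry'+my=0,\qquad y(0)=0,\quad y'(0)=1 .
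\]
The Dirichlet eigenvalues of this Hermite operator on $(0,\infty)$ are $1,3,5,\dots$. Since $m>3$, Sturm's oscillation theorem shows that $y$ has at least two positive zeros. So the limit angle reaches $2\pi$, and the claim follows.

Fix such an $N\ge3$. Let $I$ be the set of $m\in[1,3+\eps]$ for which $\omega_m$ exceeds $3\pi/2$ somewhere in $[0,\pi/2)$. The right-hand side of \eqref{ode} is positive at $\omega=3\pi/2$, so these solutions stay above $3\pi/2$ afterwards.

For each $\delta\in(0,\pi/2)$ there is $\vartheta_\delta<\pi/2$ such that the right-hand side of \eqref{ode} is negative at $\omega=3\pi/2-\delta$, for all $\vartheta\ge\vartheta_\delta$ and $m\in[1,3+\eps]$. Let $J$ be the set of $m$ such that $\omega_m(\vartheta)<3\pi/2-\delta$ for some $\delta$ and some $\vartheta\ge\vartheta_\delta$. These solutions stay below $3\pi/2-\delta$ afterwards.

The sets $I$ and $J$ are relatively open and disjoint, with $1\in J$ and $3+\eps\in I$. So some $m\in(1,3+\eps)$ belongs to neither, and for this $m$ we have $\omega_m\to3\pi/2$ as $\vartheta\to\pi/2$.

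The corresponding $\psi$ vanishes at $0$ and changes sign where $\omega=\pi$. Moreover $\psi'/\psi=m\cot\omega\to0$ at the pole. Thus $u$ is locally Lipschitz, and it is a classical solution off the $x_N$-axis. The axis has codimension at least two and the flux is locally bounded, so $u$ is a weak solution in all of $\R^N_+$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKSZ} H. Aikawa, T. Kilpel\"ainen, N. Shanmugalingam and X. Zhong, Boundary Harnack principle for $p$-harmonic functions in smooth Euclidean domains, \emph{Potential Anal.} 26 (2007), 281--301.

\bibitem{ACF} H. W. Alt, L. A. Caffarelli and A. Friedman, Variational problems with two phases and their free boundaries, \emph{Trans. Amer. Math. Soc.} 282 (1984), 431--461.

\bibitem{AC} B. Andrews and J. Clutterbuck, Sharp modulus of continuity for parabolic equations on manifolds and lower bounds for the first eigenvalue, \emph{Anal. PDE} 6 (2013), 1013--1024.

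\bibitem{Ar} G. Aronsson, On certain singular solutions of the partial differential equation $u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}=0$, \emph{Manuscripta Math.} 47 (1984), 133--151.

\bibitem{BDN} L. Behn, L. Diening and S. Nowak, On gradient regularity of $p$-harmonic functions and the $C^{p'}$-conjecture, arXiv:2612.21231.

\bibitem{BC} Ph. B\'enilan and M. G. Crandall, Regularizing effects of homogeneous evolution equations, in \emph{Contributions to Analysis and Geometry}, Johns Hopkins Univ. Press, 1981, 23--39.

\bibitem{CM} A. Cianchi and V. Maz'ya, Second-order regularity for parabolic $p$-Laplace problems, \emph{J. Geom. Anal.} 30 (2020), 1565--1583.

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, \emph{Bull. Amer. Math. Soc.} 27 (1992), 1--67.

\bibitem{DKM} C. De Filippis, T. Kuusi and G. Mingione, Degenerate nonlinear Calder\'on--Zygmund theory, arXiv:2612.24265.

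\bibitem{FH} S. Friedland and W. K. Hayman, Eigenvalue inequalities for the Dirichlet problem on spheres and the growth of subharmonic functions, \emph{Comment. Math. Helv.} 51 (1976), 133--161.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{GL} A. Goffi and T. Leonori, On maximal regularity estimates for quasilinear evolution equations via the integral Bernstein method, arXiv preprint, 2023.

\bibitem{IL} H. Ishii and P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, \emph{J. Differential Equations} 83 (1990), 26--78.

\bibitem{IM} T. Iwaniec and J. J. Manfredi, Regularity of $p$-harmonic functions on the plane, \emph{Rev. Mat. Iberoamericana} 5 (1989), 1--19.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

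\bibitem{Lie} G. M. Lieberman, Boundary regularity for solutions of degenerate elliptic equations, \emph{Nonlinear Anal.} 12 (1988), 1203--1219.

\bibitem{LR} T. Lindvall and L. C. G. Rogers, Coupling of multidimensional diffusions by reflection, \emph{Ann. Probab.} 14 (1986), 860--872.

\bibitem{MSTU} J. J. Manfredi, A. Sobral, E. V. Teixeira and J. M. Urbano, Higher-order estimates for $p$-harmonic functions in the plane, arXiv:2611.24842.

\bibitem{Oh} J. Oh, Sharp regularity of $p$-harmonic functions near $p=2$, arXiv:2612.13058.

\bibitem{Cp} Proof of the $C^{p'}$-regularity conjecture, preprint, arXiv:2612.21067.

\bibitem{Ve} L. V\'eron, \emph{Local and Global Aspects of Quasilinear Degenerate Elliptic Equations}, World Scientific, 2017.

\end{thebibliography}

\end{document}
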